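\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Per}{Per}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[De Giorgi's Conjecture for a Fourth-Order Equation]{De Giorgi's Conjecture for the Fourth-Order Allen--Cahn Equation up to Dimension Eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the equation $\Delta^2u-\beta\Delta u=u-u^3$ in $\RR^N$ with $\beta\ge\sqrt8$ it is shown that a solution which increases from $-1$ to $1$ in one direction is one-dimensional when $N\le 8$. The condition at infinity is not needed when $N\le3$. A similar result is obtained for minimizers with values in $[-1,1]$ when $N\le7$. For $0\le\beta<\sqrt8$ no solution increases from $-1$ to $1$.
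\end{abstract}

\maketitle

\section{Introduction}

Much of the theory of the Allen--Cahn equation $-\Delta u=u-u^3$ grew out of a conjecture of De Giorgi \cite{DG}: a solution in $\RR^N$ with $|u|\le1$ and $\partial_Nu>0$ should depend on one variable only, at least for $N\le8$. This was proved for $N=2$ in \cite{GG} and for $N=3$ in \cite{AC}. Savin \cite{S09} proved it for $N\le 8$ under the additional condition
\begin{equation}\label{lim}
\lim_{x_N\to\pm\infty}u(x',x_N)=\pm1\quad\text{for each } x'\in\RR^{N-1},
\end{equation}
and counterexamples exist for $N\ge9$ \cite{dPKW}. The maximum principle enters all these proofs, and one may ask what remains true for equations of higher order. The standard fourth-order model is
\begin{equation}\label{efk}
\Delta^2u-\beta\Delta u=u-u^3\quad\text{in }\RR^N,
\end{equation}
known as the stationary extended Fisher--Kolmogorov equation \cite{DvS} or the fourth-order Allen--Cahn equation. Its energy is
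$$
\cE(u;\Omega):=\int_\Omega e(u)\dd x,\qquad e(u):=\frac12(\Delta u)^2+\frac\beta2|\nabla u|^2+\frac14(1-u^2)^2 .
$$
In one space dimension, Peletier and Troy \cite{PT} showed that for $\beta\ge\sqrt8$ there is an odd increasing solution $\phi$ with $\phi(\pm\infty)=\pm1$, called the \textsl{kink}; see also \cite{vdB}. For $0\le\beta<\sqrt8$, solutions converging to $\pm1$ oscillate around their limit. In higher dimensions, Bonheure and Hamel \cite{BH} proved one-dimensional symmetry for $\beta\ge\sqrt8$ when the limits \eqref{lim} are \emph{uniform} in $x'$, which is the analogue of Gibbons' conjecture. Uniformity confines the interface to a slab from the outset, so that the dimension plays no role. Without it one faces the fourth-order version of De Giorgi's question, for which we know of no answer in any dimension $N\ge2$.

Our starting point is the idea behind the sign-preserving property of Lauren\c cot and Walker \cite{LW}. They write a fourth-order operator as a product of two second-order operators obeying the maximum principle, and they draw conclusions from hypotheses on $u$ alone, although nothing is prescribed for the intermediate unknown. A factorization of \eqref{efk} was already used in \cite{vdB,BH}. Here we use it in a situation similar to that of \cite{LW}: the sign of $u$ is known in a ball, nothing is known about $\Delta u$, and we derive a sharp comparison between $u$ and the kink in the whole space. This leads to the following result.

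\begin{theorem}\label{T1}
Let $\beta\ge\sqrt8$ and let $u\in C^4(\RR^N)$ be a solution to \eqref{efk} with $|u|\le1$ and $\partial_Nu>0$. Assume that either $N\le3$, or $N\le8$ and \eqref{lim} holds. Then there are a unit vector $\nu$ and $t\in\RR$ such that
\begin{equation}\label{oned}
u(x)=\phi(x\cdot\nu+t),\qquad x\in\RR^N .
\end{equation}
\end{theorem}

\begin{remark}
The restriction on $\beta$ cannot be relaxed: for $0\le\beta<\sqrt8$ no solution satisfies $\partial_Nu>0$ and \eqref{lim}, see Proposition~\ref{Posc}. In view of \cite{dPKW} we expect counterexamples for $N\ge9$, but we do not construct any. Nor do we remove \eqref{lim} for $4\le N\le8$.
\end{remark}

We call a solution $u$ to \eqref{efk} with $|u|\le1$ a \textsl{minimizer} if $\cE(u;B)\le\cE(u+\varphi;B)$ for every ball $B$ and every $\varphi\in C_c^\infty(B)$ with $|u+\varphi|\le1$. Theorem~\ref{T1} will follow from a statement which is valid in every dimension.

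\begin{theorem}\label{T2}
Let $\beta\ge\sqrt8$, $N\ge2$, and let $u$ be a minimizer. Assume that every sequence $r_j\to\infty$ has a subsequence along which $u(r_jx)$ converges in $L^1_{\rm loc}(\RR^N)$ to $\sign(x\cdot\nu)$ for some unit vector $\nu$, which may depend on the subsequence. Then $u$ is of the form \eqref{oned}.
\end{theorem}

The outline of the proof is that of Savin \cite{S09,S17,S18}: one touches the zero set of $u$ with large balls, estimates the measure of the contact set, and excludes a second sheet by an energy bound. Savin's work and its nonlocal counterparts \cite{S18,DSV} concern operators of order at most two. For \eqref{efk} the truncation arguments which yield minimality and density estimates are not available, and we have no monotonicity formula. In Section~\ref{S2} we use the factorization to obtain a Harnack inequality and the minimality of monotone solutions. The comparison in a ball is proved in Section~\ref{S3}, and it gives the density estimate needed for the blow-down analysis of Section~\ref{S4}. Theorem~\ref{T2} is proved in Section~\ref{S5}. Its applications, including Theorem~\ref{T1}, are collected in Section~\ref{S6}. One of them is the classification of minimizers:

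\begin{theorem}\label{T3}
Let $\beta\ge\sqrt8$ and $N\le7$. Then every minimizer is either one of the constants $\pm1$ or of the form \eqref{oned}.
\end{theorem}

\section{Factorization and Minimality}\label{S2}

Except in Subsection~\ref{Sosc} we assume $\beta\ge\sqrt8$. Constants $C$, $C_i$, $c$ are positive and depend only on $N$ and $\beta$; further dependence is indicated by a subscript, as in $C_L$. Let $\cS$ be the set of classical solutions to \eqref{efk} with $|u|\le1$, and let $\cM\subset\cS$ be the set of minimizers. Both sets are invariant under rigid motions, reflections, and $u\mapsto-u$. By interior elliptic estimates, the derivatives of any given order are bounded uniformly on $\cS$. Hence $\cS$ is compact in $C^k_{\rm loc}$ for every $k$.

Since $\beta\ge\sqrt8$, there are $a,b>0$ with $a+b=\beta$ and $ab=2$. Set
$$
g(s):=\frac{3s-s^3}{2}\ \text{ for }|s|\le1,\qquad g(s):=\sign s\ \text{ for }|s|>1 .
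$$
Then $g\in C^{1,1}(\RR)$, $0\le g'\le3/2$, and $g'>0$ in $(-1,1)$. For $|u|\le 1$, equation \eqref{efk} is equivalent to the system
\begin{equation}\label{sys}
(a-\Delta)u=a\gamma,\qquad (b-\Delta)\gamma=b\,g(u).
\end{equation}
Let $G_a$ be the convolution kernel of $a(a-\Delta)^{-1}$ and put $K:=G_a*G_b$. The kernel $K$ is positive and radial, has integral one, and has a finite exponential moment. Bounded solutions to each equation in \eqref{sys} are unique by the maximum principle, so that
\begin{equation}\label{conv}
u=K*g(u),\qquad u\in\cS .
\end{equation}
In particular, $|u|<1$ unless $u\equiv\pm1$. It follows that $\cM$ is closed in $\cS$. Indeed, $\pm1\in\cM$; and if $u_j\in\cM$ converges to $u$ with $|u|<1$ and $\varphi$ is admissible for $u$, then for $0<s<1$ the function $s\varphi$ is admissible for $u_j$ when $j$ is large.

The equilibria $\pm1$ of the one-dimensional equation are hyperbolic, so $1-\phi^2$ and the derivatives of $\phi$ decay exponentially. With $k(s):=\int K(x',s)\dd x'$, differentiating \eqref{conv} gives
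\begin{equation}\label{kink}
\phi'=k*(g'(\phi)\phi')>0 .
\end{equation}
We write $\sigma:=\int_\RR e(\phi)\dd s$ for the energy of the kink.

\begin{lemma}\label{Lhar}
Let $u\in\cS$, $\eps>0$, and let $\Psi\ge u$ be a bounded Lipschitz function with $|K*g(\Psi)-\Psi|\le\eps$ in $\RR^N$. Then, for all $x_0\in\RR^N$ and $L>0$,
$$
\sup_{B_L(x_0)}(\Psi-u)\le C_L\big(\Psi(x_0)-u(x_0)+\eps\big).
$$
\end{lemma}

\begin{proof}
Put $F:=g(\Psi)-g(u)\ge0$ and $y:=K*F\ge0$. By \eqref{conv} we have $|y-(\Psi-u)|\le\eps$, hence $F\le\frac32(y+\eps)$. The factorization gives $(a-\Delta)y=a\,G_b*F\ge0$. Therefore the spherical means of $y$ around $x_0$ do not exceed $y(x_0)m$, where $m$ is the regular radial solution to $\Delta m=am$ equal to $1$ at the center. Thus $\|y\|_{L^1(B_{L+1}(x_0))}\le C_Ly(x_0)$. Moreover,
$$
(a-\Delta)(b-\Delta)y=2F=V(y+\eps)\quad\text{with }0\le V\le3 .
$$
Interior $L^p$ estimates for this linear equation yield $y\le C_L(y(x_0)+\eps)$ in $B_L(x_0)$, and the claim follows.
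\end{proof}

For second-order equations, the next lemma goes back to \cite{AAC,JM}. We pass to the dual variable $g(u)$ and then use a calibration in the spirit of the nonlocal one in \cite{CEF}.

\begin{lemma}\label{Lcal}
Let $(u^t)_{t\in\RR}$ be a family in $\cS$ such that, for each $x$, the map $t\mapsto u^t(x)$ is an increasing homeomorphism of $\RR$ onto $(-1,1)$. Then $u^0\in\cM$. In particular, $\phi(x\cdot\nu+t)$ is a minimizer, and so is any $u\in\cS$ satisfying $\partial_Nu>0$ and \eqref{lim}.
\end{lemma}

\begin{proof}
Let $u:=u^0$ and $\tilde u:=u+\varphi$ with $\varphi\in C_c^\infty(B)$. It suffices to consider the case $|\tilde u|<1$. Define the compactly supported functions
$$
\chi:=g(\tilde u)-g(u),\qquad D:=\int_u^{\tilde u}(s-u)g'(s)\dd s=\chi\varphi-\int_u^{\tilde u}\big(g(s)-g(u)\big)\dd s ,
$$
and let $\mathcal P:=\frac12(a-\Delta)(b-\Delta)$, whose inverse is convolution with $K$. Since $\mathcal Pu=g(u)$ and the symbol of $\mathcal P$ is positive,
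\begin{align*}
\frac{\cE(\tilde u;B)-\cE(u;B)}2&=\int\Big(\frac12\varphi\,\mathcal P\varphi-\chi\varphi+D\Big)\dd x\\
&\ge\int D\dd x-\frac12\iint K(x-y)\chi(x)\chi(y)\dd x\dd y .
\end{align*}
Write $\tilde u(x)=u^{\tau(x)}(x)$, let $I_x$ be the interval between $0$ and $\tau(x)$, and let $m_x$ be the Stieltjes measure of $t\mapsto g(u^t(x))$. Then $|\chi(x)|=m_x(I_x)$, and \eqref{conv} gives
\begin{align*}
D(x)&=\int_{I_x}|u^t(x)-u^0(x)|\,m_x(\mathrm dt)=\int K(x-y)\,(m_x\otimes m_y)(T_x)\dd y,\\
T_x&:=\{(t,s):\ t\in I_x,\ s\text{ lies between }0\text{ and }t\}.
\end{align*}
If $\chi(x)\chi(y)>0$, then $I_x$ and $I_y$ lie on the same side of $0$, so $I_x\times I_y$ is covered by $T_x$ and $\{(t,s):(s,t)\in T_y\}$. Hence, for all $x$ and $y$,
$$
\chi(x)\chi(y)\le(m_x\otimes m_y)(T_x)+(m_y\otimes m_x)(T_y).
$$
Integrating against $K(x-y)$ proves $\cE(\tilde u;B)\ge\cE(u;B)$. The last assertion is obtained by taking translates.
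\end{proof}

\begin{lemma}\label{Lglue}
Let $u\in\cM$ and $w\in C^\infty(\RR^N)$ with $|w|\le1$. For concentric balls of radii $r\ge1$ and $s\ge r+2$,
$$
\cE(u;B_r)\le\cE(w;B_s)+\frac C{s-r}\int_{B_s\setminus B_r}\big(e(u)+e(w)+|u-w|\big)\dd x .
$$
In particular, $\cE(u;B_r)\le Cr^{N-1}$ for $r\ge1$, and $0\notin\cM$.
\end{lemma}

\begin{proof}
Choose $\rho\in[r,s-1]$ so that the shell $B_{\rho+1}\setminus B_\rho$ carries at most the fraction $2/(s-r)$ of the last integral. Compare $u$ with $\tilde u:=u+\zeta(w-u)$, where $\zeta\in C_c^\infty(B_{\rho+1};[0,1])$ equals $1$ in $B_\rho$ and $\|\zeta\|_{C^2}\le C$. In the shell, $e(\tilde u)\le C(e(u)+e(w)+|u-w|)$, which gives the inequality. For the second assertion take $w\equiv1$ and $s=r+2$.
\end{proof}

\begin{lemma}\label{Lsign}
For each $\eta>0$ there is $\rho>0$ such that $u(x)\le-1+\eta$ whenever $u\in\cM$ and $u\le0$ in $B_\rho(x)$.
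\end{lemma}

\begin{proof}
Otherwise, compactness provides $u\in\cM$ with $m:=\sup u\in(-1,0]$. Passing to a limit of translates, we may assume $u(0)=m$. Then $m=(K*g(u))(0)\le g(m)\le m$. Equality forces $u\equiv m$ and $g(m)=m$, that is, $u\equiv0$. This contradicts Lemma~\ref{Lglue}.
\end{proof}

\section{Comparison Property in a Ball}\label{S3}

We now show that the sign of $u$ in a large ball controls $u$ everywhere, with an error of the order of the curvature of the ball. We shall use the inequality
\begin{equation}\label{geo}
0\le|y|-\frac{x\cdot y}{|x|}\le\frac{|y-x|^2}{2|x|},\qquad x\ne0,
\end{equation}
which is a consequence of $2|x||y|\le|x|^2+|y|^2$.

\begin{proposition}\label{Pball}
There are $R_0,A>0$ such that, if $u\in\cM$, $R\ge R_0$, and $u\le0$ in $B_R(z)$, then
$$
u(x)\le\phi(|x-z|-R)+\frac AR,\qquad x\in\RR^N .
$$
\end{proposition}

\begin{proof}
Let $z=0$, let $R$ be large, and set $\Phi_t(x):=\phi(|x|-R+t)$ for $0\le t\le R/2$. We first check that
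\begin{equation}\label{res}
|K*g(\Phi_t)-\Phi_t|\le C_1/R\quad\text{in }\RR^N .
\end{equation}
At a point $x$ with $|x|\ge R/4$, this follows from \eqref{geo} by comparing $\Phi_t(y)$ with the solution $\phi(x\cdot y/|x|-R+t)$ to \eqref{conv}. If $|x|\le R/4$, both terms are within $Ce^{-cR}$ of $-1$.

We claim that there are constants $\eta_1$ and $C_2$ with the following property:
\begin{equation}\label{claim}
\begin{gathered}
\text{if }5C_1/R\le\eta\le\eta_1\text{ and }u\le\Phi_t+\eta\text{ with equality at some point }x_0,\\
\text{then }t\le C_2\eta<1 .
\end{gathered}
\end{equation}
Take $\eta_1\le1/12$ and note that $g'(s)\le1/2$ for $|s|\ge5/6$. Choose $L_0,L_1$ with $\phi(L_0)=11/12$ and $\int_{|y|>L_1}K\le1/4$. The difference $g(\Phi_t+\eta)-g(\Phi_t)$ lies in $[0,3\eta/2]$, and it is at most $\eta/2$ where $||x|-R+t|\ge L_0$. If we had $||x_0|-R+t|\ge L_0+L_1$, then \eqref{conv} and \eqref{res} would give
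$$
u(x_0)\le\big(K*g(\Phi_t+\eta)\big)(x_0)\le\Phi_t(x_0)+\frac{C_1}R+\frac{3\eta}4<\Phi_t(x_0)+\eta ,
$$
which is false. So $x_0$ is within distance $L_0+L_1+1$ of a point $x_1$ with $|x_1|=R-t+\min\{t,1\}$. Since $|x_1|\le R$, we have $u(x_1)\le0$. Lemma~\ref{Lhar} applies to $\Psi=\Phi_t+\eta$ with $\eps=2\eta$ and yields
$$
\phi(\min\{t,1\})\le\Psi(x_1)-u(x_1)\le C\eta .
$$
This proves \eqref{claim} for $\eta_1$ small enough.

By Lemma~\ref{Lsign}, $u\le-1+\eta_1$ in $B_{R-\rho_1}$ for some constant $\rho_1$. Fix $t_1>1$ with $\phi(t_1-\rho_1)\ge1-\eta_1$. Then $u\le\Phi_{t_1}+\eta_1$ in $\RR^N$. We first decrease $\eta$ from $\eta_1$ to $5C_1/R$, keeping $t=t_1$, and then decrease $t$ from $t_1$ to $5C_1C_2/R$. All the barriers $\Phi_t+\eta$ involved exceed $1$ outside one compact set. Hence the inequality $u\le\Phi_t+\eta$ can only be lost after a contact has occurred, and \eqref{claim} excludes a contact before the end of this deformation. Since $\phi$ is Lipschitz, the proposition follows.
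\end{proof}

The first consequence concerns points where the zero set is touched by a large ball.

\begin{corollary}\label{Ccon}
Let $u\in\cM$, $R\ge R_0$, $u(0)=0$, and $u\le0$ in $B_R(-Re_N)$. Then, for every $L>0$,
\begin{equation}\label{close}
u\le\phi(x_N)+\frac{C(1+|x|^2)}R\ \text{ in }\RR^N,\qquad\|u-\phi(x_N)\|_{C^2(B_L)}\le\frac{C_L}R .
\end{equation}
Moreover, after enlarging $R_0$, the set $\{u=0\}\cap B_2$ is a smooth hypersurface of area at most $C$, whose principal curvatures at $0$ are bounded in modulus by $C_0/R$.
\end{corollary}

\begin{proof}
Let $\Phi(x):=\phi(|x+Re_N|-R)$. By \eqref{geo}, $0\le\Phi-\phi(x_N)\le C|x|^2/R$, so the first inequality follows from Proposition~\ref{Pball}. In view of \eqref{res}, Lemma~\ref{Lhar} applies to $\Psi=\Phi+A/R$ with $\eps=C/R$ and $x_0=0$. It gives $|u-\phi(x_N)|\le C_L/R$ in $B_{L+1}$. The difference $u-\phi(x_N)$ solves a linear elliptic equation with uniformly smooth coefficients, whence the $C^2$ bound. For large $R$ we thus have $\partial_Nu\ge c$ and $|\nabla_{x'}u|+|D^2_{x'}u|\le C/R$ in $B_2$. Since also $\nabla_{x'}u(0)=0$, the last assertion follows.
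\end{proof}

The second consequence is a one-sided form of the minimal surface equation.

\begin{lemma}\label{Lvis}
Let $N\ge2$, $u_j\in\cM$, $u_j(0)=0$, and $R_j\to\infty$. Let $\Sigma_j=\{x_N=h_j(x')\}$ be graphs over domains exhausting $\RR^{N-1}$, with $h_j(0)=0$, $\nabla h_j(0)=0$, and
$$
R_jh_j\to q(x'):=\tfrac12Qx'\cdot x'\quad\text{in }C^1_{\rm loc}
$$
for a symmetric matrix $Q$. If $u_j\le0$ in every ball of radius $R_j$ tangent to $\Sigma_j$ from below, then $\tr Q\le0$.
\end{lemma}

\begin{proof}
By \eqref{close}, a subsequence of $Z_j:=R_j(\phi(x_N)-u_j)$ converges locally uniformly to some $Z$, and $Z_j\ge-C(1+|x|^2)$. By \eqref{conv}, $Z_j=K*(V_jZ_j)$, where $0\le V_j\le3/2$ and $V_j\to V:=g'(\phi(x_N))$ pointwise. Fatou's lemma gives $Z\ge K*(VZ)$.

Fix $x$ and let $z_j$ be the center of the ball tangent to $\Sigma_j$ at $(x',h_j(x'))$. As $\nabla h_j(x')=O(R_j^{-1})$, we have $|x-z_j|-R_j=x_N-h_j(x')+O(R_j^{-2})$. Proposition~\ref{Pball} then shows that
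$$
Y:=Z-q(x')\phi'(x_N)\ge-A .
$$
By \eqref{kink} and the radial symmetry of $K$,
$$
K*(qV\phi')=q\phi'+\kappa(x_N)\tr Q,\qquad\kappa(s):=\frac12\int K(y)\,y_1^2\,(V\phi')(s-y_N)\dd y>0 .
$$
Hence $Y\ge K*(VY)+\kappa\tr Q$. The upper semicontinuous function $y(s):=\inf_{x'}Y(x',s)\ge-A$ therefore satisfies $y\ge k*(Vy)+\kappa\tr Q$. Choose $t>0$ so large that $\{y\le t\phi'\}$ has positive measure, and set $y_t:=\min\{y,t\phi'\}$, a bounded function. Using \eqref{kink} on the set $\{y>t\phi'\}$, we get
$$
y_t-k*(Vy_t)\ge\kappa\,\mathbf 1_{\{y\le t\phi'\}}\tr Q\quad\text{in }\RR .
$$
Multiply by $V\phi'$ and integrate. The left-hand side gives zero by \eqref{kink}, so $\tr Q\le0$.
\end{proof}

\section{Blow-Down Limits of Minimizers}\label{S4}

We begin with a density estimate. Its second-order counterpart is due to Caffarelli and C\'ordoba \cite{CC}; here it is derived from the curvature bound of Corollary~\ref{Ccon}.

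\begin{lemma}\label{Lden}
If $u\in\cM$, $u(x_0)=0$, and $r\ge1$, then $\cE(u;B_{3r}(x_0))\ge cr^{N-1}$.
\end{lemma}

\begin{proof}
Let $x_0=0$, $\Gamma:=\{u=0\}$, and $\cE_0:=\cE(u;B_{3r})$. The gradient bound gives $\cE(u;B_1(p))\ge c$ for $p\in\Gamma$. Thus every subset of $\Gamma\cap\bar B_{2r}$ is covered by at most $C\cE_0$ balls of radius $2$ centered in that subset. In particular, the $R_0$-neighborhood of $\Gamma\cap\bar B_{2r}$ has volume at most $C\cE_0$. Let $\Gamma'$ be the set of $p\in\Gamma\cap\bar B_{2r}$ lying on the boundary of a ball of radius $R_0$ which does not meet $\Gamma$. By Corollary~\ref{Ccon}, applied to $\pm u$, the set $\Gamma$ is smooth near $\Gamma'$, with unit normal $\nu$, and $\mathcal H^{N-1}(\Gamma')\le C\cE_0$.

Each $x\in B_r$ has a nearest point $p\in\Gamma\cap\bar B_{2r}$, at a distance $t\le r$. If $t\ge R_0$, then $p\in\Gamma'$, $x=p\pm t\nu(p)$, and the principal curvatures at $p$ are bounded by $C_0/t$. So the Jacobian of $(p,t)\mapsto p\pm t\nu(p)$ is at most $(1+C_0)^{N-1}$ at such pairs. The area formula now gives $|B_r|\le C\cE_0+Cr\cE_0$.
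\end{proof}

The $\Gamma$-limit of the rescaled energies was identified in \cite{HPS}. We need the corresponding statement for minimizers and include a proof. For sets of finite perimeter we refer to \cite{Ma}.

\begin{proposition}\label{Pblow}
Let $u_j\in\cM$ and $r_j\to\infty$. Set $U_j(x):=u_j(r_jx)$ and $\mu_j(\Omega):=r_j^{1-N}\cE(u_j;r_j\Omega)$. Then there is a locally perimeter-minimizing set $E$ such that, along a subsequence,
$$
U_j\to 2\cdot\mathbf 1_E-1\ \text{ in }L^1_{\rm loc},\qquad\mu_j\rightharpoonup\sigma|D\mathbf 1_E| .
$$
Furthermore, every limit point of zeros of $U_j$ belongs to $\supp|D\mathbf 1_E|$.
\end{proposition}

\begin{proof}
By Lemma~\ref{Lglue} the measures $\mu_j$ are locally bounded, so we may assume $\mu_j\rightharpoonup\mu$. Since $|\nabla(u-u^3/3)|\le Ce(u)$, the functions $U_j-U_j^3/3$ are bounded in $BV_{\rm loc}$. Also $1-U_j^2\to0$ in $L^2_{\rm loc}$. Hence a subsequence of $U_j$ converges to $2\cdot\mathbf 1_E-1$, where $E$ has locally finite perimeter.

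Let $x_0$ be a point of the reduced boundary of $E$, with inner normal $\nu$, and let $H:=\{(x-x_0)\cdot\nu>0\}$. Apply Lemma~\ref{Lglue} to the minimizer $\phi((x-r_jx_0)\cdot\nu)$ and to $w=u_j$, in the balls of center $r_jx_0$ and radii $(1-\delta)\rho r_j$ and $\rho r_j$. The energy terms in the remainder are $O(r_j^{N-2})$. With $\omega_{N-1}$ denoting the volume of the unit ball of $\RR^{N-1}$, we obtain
$$
\sigma\omega_{N-1}(1-\delta)^{N-1}\rho^{N-1}\le\mu(\bar B_\rho(x_0))+\frac C{\delta\rho}\,|(E\triangle H)\cap B_\rho(x_0)| .
$$
The last term is $o(\rho^{N-1})$ as $\rho\to0$. Letting $\rho\to0$ and then $\delta\to0$, and differentiating measures, we find $\mu\ge\sigma|D\mathbf 1_E|$.

Next, let $F$ be an open set with smooth boundary. Let $d$ be a smooth function which is positive in $F$, negative outside $\bar F$, and equal to the signed distance near $\partial F$. For $w_j(x):=\phi(r_jd(x/r_j))$, the coarea formula and the exponential decay of the kink give $\limsup r_j^{1-N}\cE(w_j;B_{sr_j})\le\sigma\Per(F;\bar B_s)$. Lemma~\ref{Lglue} thus yields, for $0<r<s$,
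$$
\mu(B_r)\le\sigma\Per(F;\bar B_s)+\frac C{s-r}\,|(E\triangle F)\cap(B_s\setminus B_r)| .
$$
By smooth approximation \cite[Theorem~13.8]{Ma}, this holds for every $F$ of locally finite perimeter. Take $r$ with $|D\mathbf 1_E|(\partial B_r)=0$ and $F$ with $E\triangle F\Subset B_r$, and let $s\to r$. Then
$$
\sigma\Per(E;B_r)\le\mu(B_r)\le\sigma\Per(F;B_r).
$$
So $E$ is minimizing, and the choice $F=E$ gives $\mu=\sigma|D\mathbf 1_E|$. The last assertion follows from Lemma~\ref{Lden}.
\end{proof}

\section{One-Dimensional Symmetry of Flat Minimizers}\label{S5}

This section contains the proof of Theorem~\ref{T2}. We put $n:=N-1$ and denote by $B'_\rho$ the ball of $\RR^n$ with center $0$ and radius $\rho$.

\begin{proof}[Proof of Theorem~\ref{T2}]
Since $u$ changes sign, we may assume $u(0)=0$. For $r>0$ let $\Theta(r)$ be the least $\theta\ge0$ for which there is a unit vector $\nu$ such that
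$$
\pm u(x)>0\quad\text{whenever }x\in B_r\text{ and }\pm x\cdot\nu>\theta .
$$
The function $\Theta$ is non-decreasing. The hypothesis and Proposition~\ref{Pblow} give $\Theta(r)=o(r)$ as $r\to\infty$. If $\Theta\equiv0$, then $u$ has the sign of $x\cdot\nu$ for some $\nu$. Applying Proposition~\ref{Pball} to $\pm u$ in $B_R(\mp R\nu)$ and letting $R\to\infty$, we obtain $u=\phi(x\cdot\nu)$. We therefore assume for contradiction that $\Theta(r)>0$ for large $r$.

\medskip\noindent\textit{Step 1: Choice of scales.}
Choose $l_j\ge j$ with $\Theta(l_j)/l_j\ge\frac12\sup_{r\ge j}\Theta(r)/r$, and set $\theta_j:=\Theta(l_j)$ and $\eps_j:=\theta_j/l_j\to0$. Let $u_j$ be a rotation of $u$ for which $e_N$ is an optimal direction at scale $l_j$. We drop the index from $l$, $\theta$, and $\eps$.

Let $\nu_i$ be optimal for $u_j$ at scale $2^il$, with $\nu_0=e_N$. We have $\Theta(2^il)\le2^{i+1}\theta$. Looking at the sign of $u_j$ at the point of modulus $2^{i-1}l$ in the direction of $\nu_i-\nu_{i+1}$, we see that $|\nu_i-\nu_{i+1}|\le16\eps$. Hence $\pm u_j(x)>0$ if $|x|<2^il$ and $\pm x_N>(16i+2)2^i\theta$. Consequently,
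$$
\pm u_j(x)>0\quad\text{whenever }\pm x_N>C_3\theta\big(1+(|x|/l)^{3/2}\big).
$$
Write $x=(l\xi,\theta\tau)$ and consider the cylinder
$$
\mathcal C_j:=\{|x'|<3l/\eps,\ |x_N|\le3l/\eps\}=\{|\xi|<3\eps^{-1},\ |\tau|\le3\eps^{-2}\}.
$$
There $|x|/l\le|\xi|+\eps|\tau|$ and $(\eps|\tau|)^{3/2}\le\sqrt{3\eps}\,|\tau|$. So, for large $j$,
$$
\pm u_j>0\quad\text{in }\mathcal C_j\cap\{\pm\tau>\omega(\xi)\},\qquad\omega(\xi):=4C_3(1+|\xi|^{3/2}),
$$
and $\omega(\xi)<3\eps^{-2}$ for $|\xi|<3/\eps$. For such $\xi$, let $w_j^-(\xi)$ and $w_j^+(\xi)$ be the least and the greatest $\tau$ with $(l\xi,\theta\tau)\in\mathcal C_j\cap\{u_j=0\}$. For $|\xi|\ge3/\eps$ put $w_j^\pm:=\pm\omega$. Then $w_j^-$ and $-w_j^+$ are lower semicontinuous on $\RR^n$,
$$
-\omega\le w_j^-\le w_j^+\le\omega,\qquad w_j^-(0)\le0\le w_j^+(0),
$$
and in $\mathcal C_j$ we have $u_j<0$ below $w_j^-$ and $u_j>0$ above $w_j^+$. Whatever we prove for $w_j^-$ has a counterpart for $w_j^+$, obtained by considering $-u_j(x',-x_N)$.

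\medskip\noindent\textit{Step 2: Contact points.}
A paraboloid of opening $M\ge1$ and vertex $y$ is a function $P(\xi)=t-\frac M2|\xi-y|^2$. Evaluating $P$ at unit distance from $\xi$ shows that
\begin{equation}\label{slope}
P\le\omega,\quad|\xi|\le\rho,\quad P(\xi)\ge-C_\rho\quad\Longrightarrow\quad|\nabla P(\xi)|\le C'_\rho M .
\end{equation}
In the variable $x$, the graph of $P$ has Hessian $-I/R$ with $R:=l^2/(M\theta)=l/(M\eps)$. Every ball of radius $R$ tangent to this graph from below lies under it. If the point of tangency $p$ satisfies $|p|<l/\eps$, the ball also lies in $\mathcal C_j$. Hence
\begin{equation}\label{tball}
P\le w_j^-\ \text{ and }\ |p|<l/\eps\quad\Longrightarrow\quad u_j\le0\text{ in the tangent ball at }p .
\end{equation}

Let $A_M^-$ be the set of points at which some paraboloid $P\le w_j^-$ of opening $M$ touches $w_j^-$, and define $A_M^+$ symmetrically. These sets depend on $j$, are closed, and increase with $M$. Fix $M$ and $\rho$. For $\xi\in A_M^-\cap B'_\rho$ and large $j$, Corollary~\ref{Ccon} applies at $p:=(l\xi,\theta w_j^-(\xi))$ by \eqref{tball}. The normal to the tangent ball is $e_N+O(\eps)$ by \eqref{slope}, and $R\to\infty$. Thus
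\begin{equation}\label{conv2}
u_j(p+x)\to\phi(x_N)\quad\text{in }C^2_{\rm loc},\text{ uniformly for }\xi\in A_M^-\cap B'_\rho .
\end{equation}
Near $p$ the zero set of $u_j$ is a smooth graph. Since $u_j<0$ on the vertical segment of $\mathcal C_j$ below $p$, this graph corresponds to $w_j^-$ in a neighborhood of $\xi$. Rescaling the curvature bound, we obtain for large $j$ that
\begin{equation}\label{hess}
w_j^-\text{ is smooth near }\xi\quad\text{and}\quad\|D^2w_j^-(\xi)\|\le2C_0M,\qquad\xi\in A_M^-\cap B'_\rho .
\end{equation}

\medskip\noindent\textit{Step 3: Most points are contact points.}
We show that, for every $\rho>0$ and every integer $m\ge1$,
\begin{equation}\label{most}
|B'_\rho\setminus A^\pm_{2^m}|\le C_\rho/m\quad\text{for large }j .
\end{equation}
The argument is borrowed from Mooney \cite{Mo}. Write $w:=w_j^-$ and $A_M:=A_M^-$, and let $w_M$ be the supremum of all paraboloids of opening $M$ lying below $w$. The function $w_M+\frac M2|\xi|^2$ is convex, and $w_M\ge-C_\rho$ in $B'_\rho$.

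For $\xi\in B'_\rho\setminus A_M$ choose a paraboloid $P_\xi\le w_M$ of opening $M$ with $P_\xi(\xi)=w_M(\xi)$; note that $w_M(\xi)<w(\xi)$. The paraboloid $\hat P:=P_\xi-\frac M2|\cdot-\xi|^2$ has opening $2M$ and vertex
$$
y(\xi):=\xi+\frac{\nabla P_\xi(\xi)}{2M}.
$$
By \eqref{slope}, $|y(\xi)|\le C_\rho$. As $M\xi+\nabla P_\xi(\xi)$ is a subgradient of a convex function, $|y(\xi)-y(\xi')|\ge|\xi-\xi'|/2$ for any two such points $\xi$ and $\xi'$.

Since $\hat P<w$ everywhere and $w-\hat P$ tends to infinity, there is $t>0$ such that $\hat P+t$ touches $w$ from below at a point $\xi_1\in A_{2M}$. The bound $|w|\le\omega$ gives $|\xi_1|<\rho_1$, where $\rho_1$ does not depend on $M\ge1$ or $j$. We claim that $\xi_1\notin A_M$. Otherwise a paraboloid $P'\le w$ of opening $M$ touches $w$ at $\xi_1$. By \eqref{hess}, $P'$ and $\hat P+t$ have the same gradient there. Hence $\hat P+t\le P'\le w_M$, which fails at $\xi$.

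Thus all the vertices $y(\xi)$ belong to the image of $(A_{2M}\setminus A_M)\cap B'_{\rho_1}$ under the map $\xi_1\mapsto\xi_1+\nabla w(\xi_1)/(2M)$. Its Jacobian on this set is at most $(1+2C_0)^n$ by \eqref{hess}. The area formula gives
$$
|B'_\rho\setminus A_M|\le2^n(1+2C_0)^n\,|(A_{2M}\setminus A_M)\cap B'_{\rho_1}| .
$$
Summing over $M=1,2,4,\dots,2^{m-1}$ proves \eqref{most}.

\medskip\noindent\textit{Step 4: There is only one sheet.}
Let $M=2^m$ and
$$
S_j:=B'_\rho\cap A_M^-\cap A_M^+\cap\{w_j^-=w_j^+\},\qquad S_j':=(B'_\rho\cap A_M^-\cap A_M^+)\setminus S_j .
$$
Put $J_j(\xi):=\int_{-l}^le(u_j)(l\xi,s)\dd s$. By \eqref{conv2}, $J_j\ge\sigma-o(1)$ on $A_M^-\cap B'_\rho$. For $\xi\in S'_j$ the vertical line over $l\xi$ carries two distinct contact points. By \eqref{conv2} and $\phi'>0$, their distance tends to infinity uniformly in $\xi$. Hence $J_j\ge2\sigma-o(1)$ on $S'_j$. On the other hand, $u_j(l_jx)\to\sign x_N$ in $L^1_{\rm loc}$ by Step~1 and Lemma~\ref{Lsign}, so Proposition~\ref{Pblow} gives $\int_{B'_\rho}J_j\dd\xi\to\sigma|B'_\rho|$. It follows that $|S'_j|\le|B'_\rho\setminus A_M^-|+o(1)$. Together with \eqref{most}, this yields
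\begin{equation}\label{one}
\limsup_{j\to\infty}|B'_\rho\setminus S_j|\le C_\rho/m .
\end{equation}

Passing to a subsequence, we may assume that $w_j^-$ and $-w_j^+$ $\Gamma$-converge to lower semicontinuous functions $w^-$ and $-w^+$. This means that $\liminf w_j^-(\xi_j)\ge w^-(\xi)$ whenever $\xi_j\to\xi$, that $w_j^-(\xi_j)\to w^-(\xi)$ for at least one such sequence, and symmetrically for $w^+$. Clearly $-\omega\le w^-\le w^+\le\omega$. If $\xi\in S_j$, then by \eqref{slope}
$$
w_j^+(\xi')-w_j^-(\xi'')\le C_\rho M\big(|\xi'-\xi|+|\xi''-\xi|\big)\quad\text{for }\xi',\xi''\in\xi+B_1' .
$$
Hence $w^+(\xi)=w^-(\xi)$ if $\xi$ belongs to infinitely many $S_j$. Since $m$ and $\rho$ are arbitrary in \eqref{one}, we conclude that $w^+=w^-$ almost everywhere.

\medskip\noindent\textit{Step 5: The limit is affine.}
We show that $w^-$ is superharmonic in the viscosity sense. Let a quadratic polynomial $q$ touch $w^-$ strictly from below at $\xi_0$, in a neighborhood of $\xi_0$. Modify $q$ away from $\xi_0$ to get a smooth function $\tilde q$ such that $\tilde q<w^-$ in $\RR^n\setminus\{\xi_0\}$, $\tilde q\le-|\xi|^2$ for large $|\xi|$, and $\|D^2\tilde q\|\le M$ for some $M\ge1$. By $\Gamma$-convergence, there are $t_j\to0$ and $\xi_j\to\xi_0$ such that $\tilde q+t_j$ touches $w_j^-$ from below at $\xi_j$.

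Let $\Sigma_j$ be the part of the surface $x_N=\theta(\tilde q(x'/l)+t_j)$ within distance $\sqrt l$ of the contact point. Every paraboloid of opening $M$ tangent to $\tilde q+t_j$ lies below $w_j^-$. So by \eqref{tball}, $u_j\le0$ in all balls of radius $R_j:=l^2/(M\theta)$ tangent to $\Sigma_j$ from below. The slope of $\Sigma_j$ is $O(\eps)$ and the Hessian of its defining function is $D^2q/(MR_j)$. After a rigid motion taking the contact point to $0$ and the normal there to $e_N$, Lemma~\ref{Lvis} applies with $Q=D^2q/M$. It gives $\Delta q\le0$.

Thus $w^-$ is superharmonic and, by symmetry, $w^+$ is subharmonic. As they agree almost everywhere, they coincide everywhere with a harmonic function $w$, and $w_j^\pm\to w$ locally uniformly. Since $|w|\le\omega$ and $w(0)=0$, Liouville's theorem gives $w(\xi)=v\cdot\xi$ for some $v\in\RR^n$. Consequently, $\pm u_j>0$ in $B_l$ wherever $\pm(x_N-\eps v\cdot x')>o(\theta)$. This means $\Theta(l_j)=o(\theta_j)$, in contradiction with the definition of $\theta_j$.
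\end{proof}

\section{Applications}\label{S6}

We now combine Theorem~\ref{T2} with the Bernstein theorem for perimeter minimizers. We treat minimizers in Subsection~\ref{Smin}, monotone solutions in Subsections~\ref{Seight} and~\ref{Sthree}, and the range $\beta<\sqrt8$ in Subsection~\ref{Sosc}.

\subsection{Minimizers up to Dimension Seven}\label{Smin}

For $N\le7$, a locally perimeter-minimizing set $E\subset\RR^N$ with $D\mathbf 1_E\ne0$ is a half-space, see \cite{Si} and \cite[Chapter~17]{Gi}.

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $u\in\cM$ with $u\not\equiv\pm1$. By Lemma~\ref{Lsign}, $u$ has a zero, say $u(0)=0$. Let $N\ge2$. Any set $E$ given by Proposition~\ref{Pblow} with $u_j=u$ satisfies $0\in\supp|D\mathbf 1_E|$. It is thus a half-space with $0$ on its boundary, and Theorem~\ref{T2} applies. If $N=1$, the set $E$ is a half-line, so $u$ has opposite signs near $\pm\infty$. Then $u\le0$ on a maximal half-line with endpoint $x_0$, and Corollary~\ref{Ccon} with $R\to\infty$ gives $u=\phi(\pm(x-x_0))$.
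\end{proof}

\subsection{Monotone Solutions up to Dimension Eight}\label{Seight}

Let $u$ be as in Theorem~\ref{T1} and assume \eqref{lim}. Then $u\in\cM$ by Lemma~\ref{Lcal}, so Theorem~\ref{T3} settles the case $N\le7$. Let $N=8$ and $u(0)=0$. Any blow-down $E$ of $u$ is a perimeter minimizer with $0\in\supp|D\mathbf 1_E|$, and $\mathbf 1_E$ is non-decreasing in $x_8$.

Such a set is a half-space; we recall the classical argument (cf.\ \cite[Chapter~17]{Gi}). A tangent cone to $E$ at infinity is minimizing and monotone, and it is smooth away from its vertex. On its link $\Sigma$, which is compact and connected, the last component $\nu_8\ge0$ of the inner normal solves $\Delta_\Sigma\nu_8+|\mathrm{II}|^2\nu_8=0$. If $\nu_8>0$, integration gives $\mathrm{II}=0$. If $\nu_8\equiv0$, the cone is invariant along $e_8$ and hence smooth at its vertex. In both cases it is a half-space, and so is $E$ by the monotonicity formula for minimal surfaces.

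Theorem~\ref{T2} now gives \eqref{oned}. This proves Theorem~\ref{T1} under the assumption \eqref{lim}.

\subsection{Monotone Solutions up to Dimension Three}\label{Sthree}

Here we drop \eqref{lim}. Adding dummy variables if necessary, we take $N=3$. As in \cite{AC}, we first identify the limits $u^\pm:=\lim_{t\to\pm\infty}u(\cdot+te_3)\in\cS$. We do so by a stability inequality for \eqref{conv}; related two-dimensional arguments for nonlocal equations can be found in \cite{HRSV}.

The function $z:=\partial_3u>0$ solves $z=K*(Vz)$ with $V:=g'(u)$. The inequality $2\zeta(x)\zeta(y)\le\zeta(x)^2z(y)/z(x)+\zeta(y)^2z(x)/z(y)$ then gives
\begin{equation}\label{stab}
\iint K(x-y)V(x)V(y)\zeta(x)\zeta(y)\dd x\dd y\le\int V\zeta^2\dd x
\end{equation}
for bounded $\zeta$ with compact support. Property \eqref{stab} passes to limits of translates. It fails for the zero solution, as one sees by taking $\zeta=\mathbf 1_{B_r}$ with $r$ large, since then $V=3/2$.

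Let $v$ be one of $u^\pm$, assume $v\not\equiv\pm1$, and now let $V:=g'(v)>0$. Take $\zeta=|\nabla v|\eta$ in \eqref{stab}, with $\eta\ge0$ Lipschitz and compactly supported, and use $\nabla v=K*(V\nabla v)$ in the right-hand side. With
$$
I(x,y):=K(x-y)V(x)V(y)\big(|\nabla v(x)||\nabla v(y)|-\nabla v(x)\cdot\nabla v(y)\big)\ge0
$$
we obtain
$$
\iint I\,\eta(x)\eta(y)\dd x\dd y\le C\iint K(x-y)\big(\eta(x)-\eta(y)\big)^2\dd x\dd y\le C\int|\nabla\eta|^2\dd x .
$$
Choose $\eta=\eta_0(x')\vartheta(x_3/T)$, where $\eta_0=1$ in $B'_\rho$ and $\vartheta$ is a fixed cutoff equal to $1$ in $[-1,1]$. As $v$ does not depend on $x_3$, dividing by $T$ and letting $T\to\infty$ gives
$$
\iint_{B_\rho\times B_\rho}I\dd x\dd y\le C\rho\int_{\RR^2}|\nabla\eta_0|^2\dd x' .
$$
The right-hand side can be made arbitrarily small with a logarithmic cutoff. Hence $I=0$, that is, all non-zero values of $\nabla v$ point in the same direction. So $v=U(x\cdot\nu)$ with $U$ non-decreasing. The limits $U(\pm\infty)$ are constant solutions satisfying \eqref{stab}, and therefore differ from $0$. Since $v\not\equiv\pm1$, we get $U(\pm\infty)=\pm1$, and $U'>0$ as in \eqref{kink}.

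Consequently, either $u^-\equiv-1$, or the translates of $u^-$ fill the region between $-1$ and $u^-$. The same holds between $u^+$ and $1$. We join these translates to the family $u(\cdot+te_3)$, $t\in\RR$, and reparametrize. The resulting family satisfies the hypothesis of Lemma~\ref{Lcal}. Thus $u\in\cM$, and Theorem~\ref{T3} completes the proof of Theorem~\ref{T1}.

\subsection{Non-Existence in the Oscillatory Range}\label{Sosc}

The factorization \eqref{sys} is lost for $0\le\beta<\sqrt8$. We record that the monotone transitions disappear with it, in every dimension.

\begin{proposition}\label{Posc}
If $0\le\beta<\sqrt8$, then no solution to \eqref{efk} satisfies both $\partial_Nu>0$ and \eqref{lim}.
\end{proposition}

\begin{proof}
Otherwise $z_j:=1-u(\cdot+je_N)$ is positive and tends to $0$ locally uniformly. Its spherical mean $\bar z_j(r)$ solves $\Delta^2\bar z_j-\beta\Delta\bar z_j+V_j(r)\bar z_j=0$, where $V_j\to2$ locally uniformly. Divide $\bar z_j$ by $\bar z_j(0)+|\Delta\bar z_j(0)|$. By continuous dependence for the radial initial value problem, a subsequence converges to a regular radial solution $Z\ge0$, $Z\not\equiv0$, of $\Delta^2Z-\beta\Delta Z+2Z=0$. Let $\lambda^2=(\beta+i\sqrt{8-\beta^2})/2$ with $\operatorname{Re}\lambda>0$. Then $Z(r)=\operatorname{Re}(\alpha\,m(\lambda r))$ for some complex $\alpha\ne0$, where $m(s)$ is the mean of $e^{sx_1}$ over the unit sphere. As $r\to\infty$, we have $m(\lambda r)\sim c\,(\lambda r)^{-(N-1)/2}e^{\lambda r}$. Since $\operatorname{Im}\lambda\ne0$, the function $Z$ changes sign, a contradiction.
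\end{proof}

\end{document}
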